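# Critical-norm bounds imply scattering for the defocusing NLS in dimensions three and four, without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $i\partial_tu+\Delta u=|u|^pu$ on $\mathbb R^3$ and $\mathbb R^4$, for every $p>2$. We prove that a solution which stays bounded in the critical Sobolev space $\dot H^s$ is global and scatters. No symmetry is assumed, and a bound in any larger space $\dot B^s_{2,r}$ with $r<\infty$ suffices. This removes the radial hypothesis from the theorems of Lu–Zheng and Murphy in the energy-supercritical range.

## 1. Introduction

Consider
$$
i\partial_tu+\Delta u=F(u),\qquad F(u)=|u|^pu,\qquad s=\frac d2-\frac2p. \tag{1.1}
$$
Put $m=(d+2)p/2$. A *strong solution* on an interval $I$ belongs to $C(J;\dot H^s)\cap L^m(J\times\mathbb R^d)$ for every compact $J\subset I$ and obeys Duhamel's formula. The *critical norm conjecture* asserts that a maximal strong solution bounded in $\dot H^s$ is global and scatters.

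### Previous results

To my knowledge, the best results for $d\in\{3,4\}$ and $p>2$ are the following; see also the summary in [12].

| $d$ | Range | Data | Authors |
|---|---|---|---|
| 4 | $1<s<3/2$ | general | Miao–Murphy–Zheng [14] |
| 4 | $s=3/2$ | general | Dodson–Miao–Murphy–Zheng [6] |
| 4 | $3/2<s<2$ | **radial** | Lu–Zheng [13] |
| 3 | $1/2<s\le3/4$ | general | Murphy [15] |
| 3 | $s=1$ | general | Colliander–Keel–Staffilani–Takaoka–Tao [5] |
| 3 | $3/4<s<3/2$, $s\ne1$ | **radial** | Murphy [16] |

Kenig and Merle [9] began the subject with the case $d=3$, $p=2$. For $d\ge5$, see Killip–Visan [10] and Li–Li [11]. Bulut [3] obtained quantitative bounds for radial solutions with $d=3$, $p=6$. Some a priori bound is necessary: Buck, Carballeira, Gómez-Serrano and Shi [2] constructed blow-up solutions for $(d,p)=(3,26)$ and $(4,8)$.

### The new result

For $N\in2^{\mathbb Z}$, let $g_N=P_Ng$ be the Littlewood–Paley pieces of $g$. Write $B_r=\dot B^s_{2,r}$, with norm
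$$\|g\|_{B_r}=\big\|N^s\|g_N\|_2\big\|_{\ell^r_N}.$$
Thus $\dot H^s=B_2\subsetneq B_r$ for $r>2$.

**Theorem 1.** *Let $d\in\{3,4\}$, $p>2$ and $2\le r<\infty$. Let $u$ be a strong solution on $I\ni t_0$ with $\sup_I\|u(t)\|_{B_r}\le E$. Then*
$$
\|u\|_{L^m(I\times\mathbb R^d)}+\sup_I\|u(t)\|_{\dot H^s}\le C(d,p,r,E)\,\|u(t_0)\|_{\dot H^s}.
$$
*A maximal strong solution that is bounded in $B_r$ on $[t_0,\sup I)$ has $\sup I=\infty$, and $e^{-it\Delta}u(t)$ converges in $\dot H^s$ as $t\to\infty$. The same holds backward in time.*

Three things are new.

1. For $d=4$, $p>4$, $r=2$, this is the theorem of Lu and Zheng without radial symmetry.
2. For $d=3$, it proves the conjecture for general data for all $1/2<s<3/2$. The energy-supercritical conjecture is therefore settled in dimensions three and four.
3. The Sobolev bound is weakened to a Besov bound. To my knowledge this is new even for radial data. It parallels the Navier–Stokes criterion of Gallagher–Koch–Planchon [7].

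The constant is not effective, and no claim is made for $r=\infty$.

### Method and credit

The main step is a Liouville theorem (Theorem 4.1). Earlier proofs apply the interaction Morawetz inequality of [4] to $P_{>M}u$. We apply it instead to
$$
w(t)=u(t)-e^{i(t-\tau)\Delta}P_{\le M}u(\tau),\qquad 0\le t\le\tau.
$$
For a solution that emits no radiation, the mass of $w$ changes only through interactions between times before $\tau$ and times after $\tau$. This change is $O(\tau^{1/2})$ rather than $O(\tau)$. Choosing $M$ in terms of it gains a power of $\tau$, so no long-time Strichartz estimate is needed.

Several ingredients have precedents.

- Su and Zhao [18] treat the focusing case $d=3$, $p=4$ with the truncation $P_{>M}u$. They also use the cancellations (3.3)–(3.4), and they close a Morawetz estimate together with future averages of $\|F(u)\|_1$.
- Subtracting a linear flow to obtain an $L^2$ remainder is familiar from the Navier–Stokes equations [17].
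- Section 5 adapts the decay recurrence of [10, 14].
- Section 6 follows the minimal-counterexample strategy of Bourgain [1] and Kenig–Merle [9], in a version that uses only weak limits.

Apart from the Strichartz estimates [8] and standard harmonic analysis, the proof is self-contained.

## 2. Preliminaries

From now on $d\in\{3,4\}$ and $p>2$. Since the spaces $B_r$ increase with $r$, we may assume $p\le r<\infty$. Set
$$
q=\frac{dp}2,\qquad \gamma=d-2-\frac2p,\qquad \mu_N(g)=N^{-2/p}\|g_N\|_\infty .
$$
Then
$$\tfrac12<s<2,\qquad p+1<q<2(p+1),\qquad \gamma\ge s-\tfrac12>0.$$
The symbol of $P_{\le N}$ is smooth and radial, takes values in $[0,1]$, equals $1$ on $|\xi|\le N$, and vanishes on $|\xi|\ge2N$. We put $P_N=P_{\le N}-P_{\le N/2}$. All frequency parameters are dyadic.

Unless stated otherwise, $C$ depends only on $d,p,r$, while the constants in $\lesssim$ may also depend on the a priori bound $E$.

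### Estimates at a fixed time

Let $\|g\|_{B_\infty}\le E$. Bernstein's inequality and interpolation give
$$
\mu_N(g)\lesssim1,\qquad \|g_N\|_k\lesssim N^{2/p-d/k}\mu_N(g)^{1-2/k}\quad(2\le k\le\infty). \tag{2.1}
$$
Hence the high frequencies are summable in $L^k$ for $2\le k<q$, and the low frequencies for $k>q$. We identify $g$ with the function $\sum_N g_N$.

In particular, $\|g_{>N}\|_{p+1}^{p+1}\lesssim N^{-\gamma}$ and $\|g_{\le N}\|_{2(p+1)}^{p+1}\lesssim N^{2-s}$. So $F(g)\in L^1+L^2$, and Bernstein gives
$$
\|P_{\le N}F(g)\|_2\lesssim N^{2-s}. \tag{2.2}
$$

For a bounded sequence in $B_r$, we write $g_n\rightharpoonup g$ if $P_Ng_n\to P_Ng$ weakly in $L^2$ for every $N$. Closed balls of $B_r$ are compact and metrizable for this convergence. By the tail bounds above, $g_n\rightharpoonup g$ implies that $P_{\le N}g_n\to P_{\le N}g$ pointwise and $g_n\to g$ in $L^{p+1}_{\rm loc}$. Consequently $P_NF(g_n)\to P_NF(g)$ weakly in $L^2$.

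**Lemma 2.1.** *If $p+1\le k<\infty$ and $1/\kappa=p/k+1/\ell\le1$, then*
$$
\|P_NF(g)\|_\kappa\le C_k\|g\|_k^p\sum_K\min(1,K/N)^2\|g_K\|_\ell .
$$

*Proof.* We use Meyer's telescoping series $F(g)=\sum_KD_K$, where
$$
D_K=F(g_{\le K})-F(g_{\le K/2})=\int_0^1F'(g_{\le K/2}+\theta g_K)g_K\,d\theta .
$$
It converges in $L^{k/(p+1)}$. Since $p>2$, we have $F\in C^3$ and $|F^{(i)}(z)|\le C|z|^{p+1-i}$ for $i\le3$. Hölder and Bernstein give
$$\|\nabla^iD_K\|_\kappa\le C_kK^i\|g\|_k^p\|g_K\|_\ell\qquad(i=0,2).$$
Use $i=2$ for $K<N$ and $i=0$ otherwise. ∎

**Lemma 2.2.** *Let $\|g\|_{B_\infty}\le E$, $\mu_K=\mu_K(g)$ and $\delta=(2-2d/5)/p>0$. Then*
$$
N^{-2/p}\|e^{it\Delta}P_NF(g)\|_\infty\lesssim N^2\langle N^2t\rangle^{-6/5}\,\Sigma_N(\mu),
$$
*where*
$$
\Sigma_N(\mu)=\Big(\sum_{K>N}\big[(N/K)^{\gamma}\mu_K^{p-1}\big]^{\frac1{p+1}}\Big)^{p+1}
+\Big(\sum_{K\le N}(K/N)^\delta\mu_K^{1-\frac4{5p}}\Big)^p\lesssim1 .
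$$

*Proof.* Write $F(g)=G_1+G_2+F(g_{\le N})$ with $|G_1|\le C|g_{>N}|^{p+1}$ and $|G_2|\le C|g_{\le N}|^p|g_{>N}|$. Hölder and Lemma 2.1 give
$$
\|G_1\|_1\lesssim\|g_{>N}\|_{p+1}^{p+1},\qquad
\|G_2\|_{10/9}+\|P_NF(g_{\le N})\|_{10/9}\lesssim N^{-s}\|g_{\le N}\|_{5p/2}^p .
$$
The dispersive and Bernstein estimates give
$$
\|e^{it\Delta}P_NG\|_\infty\le CN^{d/\kappa}\langle N^2t\rangle^{-d(1/\kappa-1/2)}\|P_NG\|_\kappa\qquad(1\le\kappa\le2).
$$
For $\kappa=1$ and $\kappa=10/9$ the decay exponent is at least $6/5$. So the claim holds with
$$N^\gamma\|g_{>N}\|_{p+1}^{p+1}+N^{-p\delta}\|g_{\le N}\|_{5p/2}^p$$
in place of $\Sigma_N(\mu)$. Now apply (2.1). ∎

### Spacetime estimates

Define $b,\alpha,\beta$ by
$$
\frac1r+\frac db=\frac2p,\qquad \frac2\alpha=1-\frac p{2r},\qquad \frac2\beta=1-\frac pb .
$$
Then $q<b<\infty$, and $(\alpha,\beta)$ is Schrödinger admissible. On a time interval, set
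$$
X=L^{2r}_tL^b_x,\qquad S=L^\infty_tL^2_x\cap L^2_tL_x^{\frac{2d}{d-2}},\qquad
\|u\|_{Y_\nu}=\big\|N^s\|u_N\|_S\big\|_{\ell^\nu}\quad(\nu=2,r).
$$
For any set $\mathcal N$ of frequencies,
$$
\Big\|\sum_{N\in\mathcal N}u_N\Big\|_X\le C\|u\|_{Y_r}^{\frac12+\frac1b}\Big(\sup_{t,\,N\in\mathcal N}\mu_N(u(t))\Big)^{\frac12-\frac1b}\le C\|u\|_{Y_r}. \tag{2.3}
$$
To see this, call the supremum $\mu$, and put $\epsilon=\|u\|_{Y_r}^{2/b}\mu^{1-2/b}$ and $H(t)=\sup_NN^{1/r}\|u_N(t)\|_b$. Bernstein gives $\|u_N\|_{L^r_tL^b_x}\le CN^{s-1/r}\|u_N\|_S$, so $\|H\|_{L^r}\le C\|u\|_{Y_r}$. Then (2.3) follows from
$$\sum_{N\in\mathcal N}\|u_N(t)\|_b\le\sum_N\min\big(\epsilon N^{1/r},H(t)N^{-1/r}\big)\le C\big(\epsilon H(t)\big)^{1/2}.$$

Since $0<s<2$, Lemma 2.1 and Young's inequality for sequences give
$$
\big\|N^s\|P_NF(u)\|_{L^{\alpha'}_tL^{\beta'}_x}\big\|_{\ell^\nu}\le C\|u\|_X^p\|u\|_{Y_\nu}. \tag{2.4}
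$$

From now on, a *solution* on $I$ is a function that lies in $Y_r(J)$ for every compact $J\subset I$, such that each $u_N\in C(I;L^2)$ solves $(i\partial_t+\Delta)u_N=P_NF(u)$. For $t_0\in J$, the Strichartz estimates give
$$
\|u\|_{Y_\nu(J)}\le C\|u(t_0)\|_{B_\nu}+C\|u\|_{X(J)}^p\|u\|_{Y_\nu(J)}. \tag{2.5}
$$
If the left side is finite, subdividing $J$ yields
$$
\|u\|_{Y_\nu(J)}\le C(\|u\|_{X(J)})\,\|u(t_0)\|_{B_\nu}. \tag{2.6}
$$
By (2.2), for all $M$ and all $\tau\in I$,
$$
u(t)-e^{i(t-\tau)\Delta}P_{\le M}u(\tau)=u_{>M}(t)-i\int_\tau^te^{i(t-\sigma)\Delta}P_{\le M}F(u(\sigma))\,d\sigma\ \in C(I;L^2). \tag{2.7}
$$

**Strong solutions exist locally, are unique, and lie locally in $Y_2$.** We recall the standard argument. Given $u_0\in\dot H^s$, consider the set
$$\{u:\ \|u\|_{Y_2}\le2C\|u_0\|_{B_2},\ \ \|u\|_X\le\epsilon,\ \ u-e^{it\Delta}u_0\in S\}$$
with the metric $\|u-v\|_S$. For small $\epsilon$ and a short time interval, (2.2)–(2.4) and Hölder show that the Duhamel map is a contraction of this set. The fixed point is a strong solution, because $Y_2\subset L^m_{t,x}$ by the Littlewood–Paley and Sobolev inequalities.

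For uniqueness, interpolation between $L^\infty_tL^q_x$ and $L^m_{t,x}$ shows that any strong solution has $F(u)\in L^p_tL^{d/2}_x$ locally. On compact intervals this space embeds in a dual Strichartz space. So two strong solutions with the same data have $u-v\in S$, and
$$\|u-v\|_S\le C(\|u\|_{L^m}+\|v\|_{L^m})^p\|u-v\|_S.$$
On short intervals this forces $u=v$.

## 3. The interaction Morawetz inequality relative to a free wave

Define
$$
\mathcal D(g)=\int|g|^4\,dx\quad(d=3),\qquad
\mathcal D(g)=\iint\frac{|g(x)|^2|g(y)|^2}{|x-y|^3}\,dx\,dy\quad(d=4).
$$
For a solution $u$ we always write
$$f(t)=\|u(t)\|_{p+1}^{p+1}=\|F(u(t))\|_1.$$

**Lemma 3.1.** *Let $u$ be a solution on a compact interval $J$, with $f$ bounded. Let $h=e^{it\Delta}P_{\le M}\phi$ with $\phi\in B_r$, and suppose that $w=u-h\in C(J;L^2)$. Put*
$$
W_0=\sup_J\|w\|_2^2,\qquad W_1=\sup_J\|w\|_{\dot H^{1/2}}^2,\qquad \Phi=\int_Jf(t)\|h(t)\|_\infty\,dt .
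$$
*Then, for $t,t'\in J$,*
$$
\big|\|w(t)\|_2^2-\|w(t')\|_2^2\big|\le C\Phi, \tag{3.1}
$$
$$
\int_J\mathcal D(w)\,dt\le C\big(W_0W_1+\Phi W_1+M\Phi W_0\big). \tag{3.2}
$$

*Proof.* Note that $W_1<\infty$ because $s>1/2$.

*Regularization.* For large $\Lambda$, let $v=P_{\le\Lambda}u$ and $z=P_{\le\Lambda}w=v-h$. Then $z$ is Lipschitz in time with values in every $H^k$, and
$$
(i\partial_t+\Delta)z=G:=P_{\le\Lambda}F(u)=F(v)+e,\qquad e=F(u)-F(v)-P_{>\Lambda}F(u).
$$
By (2.4), Hölder, Bernstein and $u\in Y_r(J)$, as $\Lambda\to\infty$,
$$
\|e\|_{L^{\alpha'}_tL^{\beta'}_x}=O(\Lambda^{-s}),\qquad
\big\||z|+|\nabla z|\big\|_{L^\alpha_tL^\beta_x}=O(\Lambda^{1/2}).
$$
Since $s>1/2$, we get $\iint|e|(|z|+|\nabla z|)\,dx\,dt\to0$. Thus every term containing $e$ below vanishes in the limit. Also $\|F(v)\|_1\le Cf$.

*Mass.* Let $\rho=|z|^2$ and $j=\operatorname{Im}(\bar z\nabla z)$. Summing over repeated indices,
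$$
\partial_t\rho=-2\operatorname{div}j+2\operatorname{Im}(\bar zG),
$$
$$
\partial_tj_k=\tfrac12\partial_k\Delta\rho-2\partial_l\operatorname{Re}(\partial_l\bar z\,\partial_kz)+2\operatorname{Re}(\bar G\partial_kz)-\partial_k\operatorname{Re}(\bar Gz).
$$
Because $\bar vF(v)$ is real,
$$
\operatorname{Im}(\bar zF(v))=-\operatorname{Im}(\bar hF(v)). \tag{3.3}
$$
Integrating the equation for $\rho$ and letting $\Lambda\to\infty$ proves (3.1).

*Morawetz.* Let $\omega(x)=x/|x|$, $\Omega=\omega*\rho$ and $\mathcal M=\int\Omega\cdot j\,dx$. Hardy's inequality, and the boundedness of multiplication by $\omega$ on $\dot H^{1/2}$, give
$$
|\Omega|\le W_0,\qquad 0\le\operatorname{div}\Omega\le CW_1,\qquad |\omega_k*j_k|\le CW_1,\qquad |\mathcal M|\le CW_0W_1 .
$$
We have $-\Delta^2|x|=8\pi\delta_0$ for $d=3$ and $-\Delta^2|x|=3|x|^{-3}$ for $d=4$. Hence, with $c_d>0$,
$$
\mathcal M'=c_d\mathcal D(z)+Q+\operatorname{Re}\int\bar G\,(2\Omega\cdot\nabla z+z\operatorname{div}\Omega)\,dx-2\int\operatorname{Im}(\bar zG)\,(\omega_k*j_k)\,dx,
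$$
where
$$
Q=2\iint\partial_l\omega_k(x-y)\big[\rho(y)\operatorname{Re}(\partial_l\bar z\,\partial_kz)(x)-j_l(y)j_k(x)\big]\,dx\,dy.
$$
The matrix $\nabla\omega$ is even and positive semidefinite. Symmetrizing in $x,y$ and applying Cauchy–Schwarz shows that $Q\ge0$.

By (3.3), the contribution of $F(v)$ to the last term of $\mathcal M'$ is at most $CW_1f\|h\|_\infty$ in absolute value.

In the contribution of $F(v)$ to the third term, substitute $z=v-h$. The part with $v$ is
$$
\operatorname{Re}\int\overline{F(v)}\,(2\Omega\cdot\nabla v+v\operatorname{div}\Omega)\,dx=\frac p{p+2}\int|v|^{p+2}\operatorname{div}\Omega\,dx\ge0. \tag{3.4}
$$
The part with $h$ is at most $C(MW_0+W_1)f\|h\|_\infty$ in absolute value, because $\|\nabla h\|_\infty\le CM\|h\|_\infty$. Integrate over $J$, let $\Lambda\to\infty$, and apply Fatou's lemma. ∎

## 4. A Liouville theorem

Call a solution on $[0,T_+)$ *non-radiating* if it is bounded in $B_r$ and $e^{-it\Delta}u(t)\rightharpoonup0$ as $t\to T_+$.

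**Theorem 4.1.** *A non-radiating solution on $[0,\infty)$ that is bounded in $L^{p+1}$ is zero.*

*Proof.* In this proof all constants may depend on $E=\sup_t\|u(t)\|_{B_r}$ and on $\sup f$. Set
$$
a=4-\frac1s\in(2,4),\qquad [g]_T=\Big(\frac1T\int_0^T|g|^a\,dt\Big)^{1/a},\qquad A(T)=\sup_{T'\ge T}[f]_{T'}.
$$
The function $A$ is finite and nonincreasing. By Hölder,
$$
\int_0^{T'}f^k\,dt\le T'A(T)^k\qquad(k=1,2,\ \ T'\ge T). \tag{4.1}
$$
Since $u$ is non-radiating, $u(\tau)=i\int_\tau^\infty e^{i(\tau-\sigma)\Delta}F(u(\sigma))\,d\sigma$ as a weak limit. For $P=P_N$ or $P=P_{\le N}$, the dispersive estimate therefore gives
$$
\|e^{i(t-\tau)\Delta}Pu(\tau)\|_\infty\lesssim\int_\tau^\infty N^d\langle N^2(\sigma-t)\rangle^{-d/2}f(\sigma)\,d\sigma. \tag{4.2}
$$

**Step 1: low frequencies can be absorbed.** Let
$$f_K(t)=\int_t^\infty K^2\langle K^2(\sigma-t)\rangle^{-d/2}f(\sigma)\,d\sigma\lesssim1.$$
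Then $[f_K]_T\lesssim A(T)$, uniformly in $K$ and $T$. Indeed, Young's inequality handles the part $\sigma\le2T$. For $t\le T$, by (4.1), the remaining part is
$$\lesssim A(T)\sum_{i\ge1}2^iTK^2\langle2^iTK^2\rangle^{-d/2}\lesssim A(T).$$

By (4.2) with $\tau=t$, we have $\mu_K(u(t))\lesssim K^\gamma f_K(t)$. So (2.1) gives
$$\|u_K(t)\|_{p+1}^{p+1}\lesssim K^{-\gamma}\mu_K(u(t))^{p-1}\lesssim K^{\gamma(p-2)}f_K(t).$$
Sum over $K\le K_0$ using the triangle inequality in $L^{a(p+1)}_tL^{p+1}_x$. This gives
$$\big[\|u_{\le K_0}\|_{p+1}^{p+1}\big]_T\lesssim K_0^{\gamma(p-2)}A(T).$$
We may therefore fix $K_0\le1$, independent of $T$, such that
$$
[f]_T\le\tfrac14A(T)+2^p\big[\|u_{>K_0}\|_{p+1}^{p+1}\big]_T\qquad\text{for all }T>0. \tag{4.3}
$$
From now on constants may depend on $K_0$.

**Step 2: $\mathcal D$ controls high frequencies.** We claim that
$$
\|g_{>K_0}\|_{p+1}^{a(p+1)}\lesssim\mathcal D(g)\qquad\text{whenever }\|g\|_{B_\infty}\le2E. \tag{4.4}
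$$
First, $\|g_K\|_4^4\le CK^{d-3}\mathcal D(g)$. This is clear for $d=3$. For $d=4$, let $\psi_K$ be the kernel of $P_K$, and use
$$|g_K|^2\le C|\psi_K|*|g|^2,\qquad (|\psi_K|*|\psi_K|)(x)\le CK|x|^{-3}.$$

Next, let $k=(a(p+1)-4)/(a-1)$. Then $k\ge2$, because $a(p-1)\ge2$. Hölder and (2.1) give
$$
\|g_K\|_{p+1}^{a(p+1)}\le\|g_K\|_4^4\,\|g_K\|_k^{a(p+1)-4}\lesssim K^{4s-3-a\gamma}\,\mathcal D(g).
$$
The exponent of $K$ is negative, since $a\gamma\ge a(s-\frac12)=4s-3+\frac1{2s}$. Summing over $K>K_0$ proves (4.4).

**Step 3: choice of a terminal time.** Define
$$
R(\tau)=\int_0^\tau\!\!\int_\tau^\infty\frac{f(t)f(\sigma)}{(\sigma-t)^{3/2}}\,d\sigma\,dt .
$$
The set $\{\tau\in[T,2T]:t<\tau<\sigma\}$ has measure at most $\min(T,\sigma-t)$. By Fubini, Young's inequality and (4.1),
$$
\int_T^{2T}R\,d\tau\lesssim\iint_{[0,4T]^2}\frac{f(t)f(\sigma)}{|\sigma-t|^{1/2}}\,d\sigma\,dt+T\int_0^{2T}f\,dt\int_{4T}^\infty\frac{f(\sigma)}{\sigma^{3/2}}\,d\sigma\lesssim T^{3/2}A(T)^2.
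$$
So there is $\tau=\tau_T\in[T,2T]$ with
$$
R(\tau)\lesssim T^{1/2}A(T)^2. \tag{4.5}
$$

For any $M$, put $h(t)=e^{i(t-\tau)\Delta}P_{\le M}u(\tau)$ and $w=u-h$. By (2.7), Lemma 3.1 applies on $[0,\tau]$. Since $M^d\langle M^2t\rangle^{-d/2}\le M^{d-3}|t|^{-3/2}$, (4.2) bounds $\Phi$. Since $w(\tau)=u_{>M}(\tau)$, (3.1) then bounds $W_0$. We obtain
$$
\Phi\lesssim M^{d-3}R(\tau),\qquad W_0\lesssim M^{-2s}+M^{d-3}R(\tau). \tag{4.6}
$$

**Step 4: choice of the frequency.** Let $M$ be the largest dyadic number with $M\le K_0/2$ and $M^{-2s}\ge R(\tau)$. Then $M^{-2s}\lesssim1+R(\tau)$. By (4.6), $\Phi+W_0\lesssim M^{-2s}$. Moreover,
$$
W_1\lesssim MW_0+\sum_{N>M}N^{1-2s}\lesssim M^{1-2s}.
$$
We also have $w_{>K_0}=u_{>K_0}$. Combining (4.4), (3.2) and (4.5),
$$
\int_0^T\|u_{>K_0}\|_{p+1}^{a(p+1)}\,dt\lesssim\int_0^\tau\mathcal D(w)\,dt\lesssim M^{1-4s}=(M^{-2s})^{a/2}\lesssim1+T^{a/4}A(T)^a .
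$$
Insert this into (4.3):
$$
[f]_T\le\Big(\tfrac14+CT^{\frac14-\frac1a}\Big)A(T)+CT^{-1/a}.
$$
Since $a<4$, the coefficient of $A(T)$ is at most $1/2$ for large $T$. Taking the supremum over all larger times gives
$$A(T)\le\tfrac12A(T)+CT^{-1/a}.$$
Thus $A(T)\lesssim T^{-1/a}$ for large $T$.

**Step 5: conclusion.** By (4.5), $R(\tau_T)\lesssim T^{1/2-2/a}\to0$. Now fix $t\ge0$ and an arbitrary $M$, and let $T\to\infty$ in (4.6). Since $u$ is non-radiating, $h(t)\to0$ pointwise. Fatou's lemma gives $\|u(t)\|_2^2\lesssim M^{-2s}$. Letting $M\to\infty$ gives $u(t)=0$. ∎

## 5. Small low frequencies imply an $L^{p+1}$ bound

**Proposition 5.1.** *For every $E$ there is $\eta=\eta(E)\in(0,1)$ with the following property. Let $u$ be a non-radiating solution on $[0,\infty)$ with $\sup_t\|u(t)\|_{B_r}\le E$. If $\sup_t\mu_N(u(t))\le\eta$ for all sufficiently small $N$, then $u$ is bounded in $L^{p+1}$, and hence $u=0$.*

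*Proof.* Write $\mu_N=\sup_t\mu_N(u(t))$. After rescaling, $\mu_N\le\eta$ for $N\le1$. Duhamel's formula from $+\infty$ and Lemma 2.2 give
$$\mu_N\lesssim\Sigma_N(\mu).$$
Fix $\theta\in(\frac\gamma{p-1},\gamma)$. For $\epsilon>0$, let
$$Z=\sup_{N\le1}\frac{\mu_N}{N^\theta+\epsilon}<\infty.$$
For $N\le1$ we estimate $\Sigma_N(\mu)$ in three ranges.

- The terms with $K>1$ contribute $\lesssim N^\gamma$.
- For $N<K\le1$, we have $\mu_K^{p-1}\le\eta^{p-2}Z\,(K/N)^\theta(N^\theta+\epsilon)$. The resulting sum converges because $\theta<\gamma$.
- For $K\le N$, we have $\mu_K^{p-4/5}\le\eta^{p-2}Z\,(N^\theta+\epsilon)$.

Thus $Z\lesssim1+\eta^{p-2}Z$. If $\eta$ is small in terms of $E$, then $Z\lesssim1$ uniformly in $\epsilon$. Hence $\mu_N\lesssim N^\theta$ for $N\le1$.

By (2.1), $\|u_N(t)\|_{p+1}^{p+1}$ is $O(N^{\theta(p-1)-\gamma})$ for $N\le1$ and $O(N^{-\gamma})$ for $N>1$. So $u$ is bounded in $L^{p+1}$, and Theorem 4.1 applies. ∎

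## 6. Weak limits of large solutions

A *frame* is a sequence $\Gamma=(t_n,x_n,N_n)$ in $\mathbb R\times\mathbb R^d\times2^{\mathbb Z}$. It acts on solutions and on data by
$$
\Gamma_nu(t,x)=N_n^{-2/p}u(t_n+N_n^{-2}t,\;x_n+N_n^{-1}x),\qquad \Gamma_n\phi=\big(\Gamma_n(e^{it\Delta}\phi)\big)\big|_{t=0}.
$$
These actions preserve the norms of $X$, $Y_r$ and $B_r$. For $\tau=t_n+N_n^{-2}t$,
$$
\Gamma_n\big(e^{-i\tau\Delta}u(\tau)\big)=e^{-it\Delta}(\Gamma_nu)(t). \tag{6.1}
$$
Two frames are *equivalent* if
$$|\log(N_n/N_n')|+N_n^2|t_n-t_n'|+N_n|x_n-x_n'|$$
is bounded, and *orthogonal* if it tends to infinity. The *trivial frame* is $(0,0,1)$. We call $\Gamma$ an *$\eta$-frame* for a sequence $u_n$ if $|P_{N_n}u_n(t_n,x_n)|\ge\eta N_n^{2/p}$.

**Lemma 6.1.** *Let $\Gamma^1,\dots,\Gamma^L$ be pairwise orthogonal frames. If $\|\phi_n\|_{B_r}\le E$ and $\Gamma_n^j\phi_n\rightharpoonup\phi^j$ for each $j$, then $\sum_j\|\phi^j\|_{B_r}^r\le E^r$.*

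*Proof.* Pass to a subsequence on which each ratio $N_n^j/N_n^k$ is constant or tends to $0$ or $\infty$. Group together the frames with constant ratios. After fixed dyadic dilations of the $\phi^j$, we may assume that the frames in a group $\mathcal G$ share one scale $N_n$.

Within $\mathcal G$, the frames differ by spacetime translations of the free flow whose parameters tend to infinity. These unitary operators converge weakly to zero on $L^2$. Bessel's inequality therefore gives, for each $K$,
$$
\sum_{j\in\mathcal G}\big(K^s\|P_K\phi^j\|_2\big)^2\le\liminf_n\big((KN_n)^s\|P_{KN_n}\phi_n\|_2\big)^2 .
$$
Since $r\ge2$, the same inequality holds with both squares replaced by $r$-th powers.

Sum it over a finite set of $K$ and over the groups. For large $n$, different groups use disjoint sets of frequencies $KN_n$, so the total is at most $E^r$. Finally, let the finite set increase to $2^{\mathbb Z}$. ∎

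**Lemma 6.2.** *Let $U_n$ be solutions on compact intervals $I_n\ni0$, bounded in $L^\infty_tB_r$. Extend $V_n(t)=e^{-it\Delta}U_n(t)$ to $[-\infty,\infty]$ by its endpoint values. Along a subsequence, $I_n$ converges to a closed interval $I$, and there is a weakly continuous $V:[-\infty,\infty]\to B_r$ such that*
$$V_n(\tau_n)\rightharpoonup V(\tau)\quad\text{whenever }\tau_n\to\tau\in[-\infty,\infty].$$
*The function $U(t)=e^{it\Delta}V(t)$ obeys Duhamel's formula on $I$. If subintervals $J_n\subset I_n$ converge to $J$ and $\|U_n\|_{X(J_n)}$ is bounded, then $U\in Y_r(J)$.*

*Proof.* By Lemma 2.2,
$$
\|P_N(V_n(t)-V_n(t'))\|_\infty\lesssim N^{2+2/p}\Big|\int_t^{t'}\langle N^2\sigma\rangle^{-6/5}\,d\sigma\Big|. \tag{6.2}
$$
So the $V_n$ are equicontinuous from the compact interval $[-\infty,\infty]$ into a weakly compact ball of $B_r$. The Arzelà–Ascoli theorem gives $V$.

Duhamel's formula passes to the limit by the weak continuity of $g\mapsto P_NF(g)$, the bound (2.2), and dominated convergence. Also $P_NU_n(t_n,x_n)\to P_NU(t,x)$ whenever $t_n\in I_n$ and $(t_n,x_n)\to(t,x)$. The last assertion therefore follows from (2.6) and Fatou's lemma. ∎

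**Lemma 6.3.** *For every $\eta>0$ there is $c(\eta)>0$, depending only on $\eta,d,p,r$, with the following property. Let $u_n$ be solutions on compact intervals $J_n$, bounded in $L^\infty_tB_r\cap X$. Let $\Gamma$ be an $\eta$-frame for $u_n$, and let $t_n,\tau_n\in J_n$. Then, along a subsequence,*
$$\Gamma_n\big(e^{-i\tau_n\Delta}u_n(\tau_n)\big)\rightharpoonup\phi\qquad\text{with }\|\phi\|_{B_r}\ge c(\eta).$$

*Proof.* Apply Lemma 6.2 to $\Gamma_nu_n$, and arrange that $N_n^2(\tau_n-t_n)\to\tau\in[-\infty,\infty]$. The limit satisfies $U\in Y_r(I)$ and $|P_1U(0,0)|\ge\eta$. By (6.1), the weak limit in the statement is $\phi=V(\tau)$.

Duhamel's formula holds with initial time $\tau$; if $\tau$ is infinite, this follows from the weak continuity of $V$. So (2.5) holds for $U$, with data norm $\|\phi\|_{B_r}$, on every subinterval of $I$ having $\tau$ as an endpoint.

Suppose $\|\phi\|_{B_r}$ is below a small constant depending only on $d,p,r$. Then (2.3), (2.5) and a continuity argument for the $X$ norm give $\|U(0)\|_{B_r}\le C\|\phi\|_{B_r}$. By Bernstein, $\eta\le C\|\phi\|_{B_r}$. ∎

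Call a solution on $[0,T_+)$, where $0<T_+\le\infty$, *bad* if it is bounded in $B_r$ and its $X([0,T_+))$ norm is infinite.

**Proposition 6.4.** *Let $u_n$ be solutions on $I_n=[t_n^-,t_n^+]$ with $\sup_{I_n}\|u_n\|_{B_r}\le E$ and $\|u_n\|_{X(I_n)}\to\infty$. Along a subsequence, there are a frame $\Gamma$ with $t_n\in I_n$ and a bad solution $U$ with the following property. For each $t$ in the lifespan of $U$, the times $\tau_n=t_n+N_n^{-2}t$ lie in $I_n$ for large $n$, and*
$$
\limsup_n\|u_n\|_{X([t_n^-,\tau_n])}<\infty,\qquad (\Gamma_nu_n)(t)\rightharpoonup U(t).
$$

*Proof.* Starting from $t_n^-$, choose consecutive intervals $I_n^1,I_n^2,\dots$ on which $u_n$ has $X$ norm $1$. For each $j$, the interval $I_n^j$ is defined for all large $n$.

*Each interval carries a frame.* By (2.6), $\|u_n\|_{Y_r(I_n^j)}\lesssim1$. By (2.1),
$$\|P_{\le K}u_n\|_{X(I_n^j)}\lesssim(K^2|I_n^j|)^{1/(2r)}.$$
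Choose $K$ with $K^2|I_n^j|\gtrsim1$ such that this norm is at most $1/2$, and apply (2.3) to the frequencies $N>K$. We obtain $\eta_0=\eta_0(E)>0$ and $\eta_0$-frames $\Gamma^j$ with
$$
t_n^j\in I_n^j,\qquad (N_n^j)^2|I_n^j|\gtrsim1. \tag{6.3}
$$

*There are finitely many classes of frames.* After a diagonal extraction, any two of the $\Gamma^j$ are equivalent or orthogonal. Suppose $L$ of them are pairwise orthogonal. Apply Lemma 6.3 to each, on a fixed finite union of the intervals and with $\tau_n=t_n^-$. Lemma 6.1 then gives $L\,c(\eta_0)^r\le E^r$.

So some equivalence class $\mathcal J$ is infinite. Let $\Gamma=\Gamma^{j_0}$, where $j_0=\min\mathcal J$, and apply Lemma 6.2 to $\Gamma_nu_n$. Call the limit $U$.

*The limit is bad.* Work in the coordinates of $\Gamma$, and consider $j\in\mathcal J$ with $j>j_0$. After another diagonal extraction, the parameters of $\Gamma^j$ converge to some $(t^j,x^j,N^j)$, and $I_n^j$ converges to an interval $I^j\subset[0,\infty)$.

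Each $I^j$ is bounded, because it precedes $t^{j'}$ for any later $j'\in\mathcal J$. The $I^j$ have disjoint interiors, and $(N^j)^2|I^j|\gtrsim1$ by (6.3). Let $T_+$ be the supremum of their right endpoints. By Lemma 6.2, $U$ is a solution on $[0,T_+)$ and has the stated convergence properties.

For $N=N^j$ we have $|U_N(t^j,x^j)|\ge\eta_0N^{2/p}$. The equation, (2.2) and Bernstein give $\|\partial_tU_N\|_\infty\lesssim N^{2+2/p}$. Hence
$$\|U(t)\|_b\gtrsim N^{-d/b}\|U_N(t)\|_\infty\gtrsim N^{1/r}$$
on a subinterval of $I^j$ of length $\gtrsim N^{-2}$. Thus $\|U\|_{X(I^j)}\gtrsim1$ uniformly in $j$, and $U$ is bad. ∎

## 7. Proof of Theorem 1

We first show that, for every $E$,
$$
\sup\big\{\|u\|_{X(J)}:\ u\text{ is a solution on a compact interval }J,\ \ \sup_J\|u\|_{B_r}\le E\big\}<\infty. \tag{7.1}
$$
Suppose not. By Proposition 6.4, bad solutions exist. Let $E_c$ be the infimum of $\sup_t\|u(t)\|_{B_r}$ over all bad solutions, and call a bad solution *minimal* if it attains $E_c$.

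Minimal solutions exist. Indeed, restrict a minimizing sequence to compact intervals on which the $X$ norms diverge. Then apply Proposition 6.4 and the weak lower semicontinuity of the norm.

**Step 1: every minimal solution $u$ is non-radiating.** Let $[0,T_+)$ be its lifespan. The estimate (6.2) shows that $e^{-it\Delta}u(t)$ has a weak limit $\phi$ as $t\to T_+$.

Apply Proposition 6.4 to $u$ on intervals $I_n$ with $t_n^-\to T_+$ and diverging $X$ norms. This gives a frame $\Gamma$ and a bad solution $U$. If $T_+=\infty$, then $t_n\to\infty$. If $T_+<\infty$, then $t_n+N_n^{-2}t<T_+$ for some fixed $t>0$, so $N_n\to\infty$. In both cases $\Gamma$ is orthogonal to the trivial frame.

Apply Lemma 6.1 to these two frames and to $\phi_n=e^{-i\tau_n\Delta}u(\tau_n)$. By (6.1),
$$
\|U(t)\|_{B_r}^r+\|\phi\|_{B_r}^r\le E_c^r\qquad\text{for every }t.
$$
Since $U$ is bad, the definition of $E_c$ forces $\phi=0$.

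**Step 2: every minimal solution has $T_+=\infty$.** Suppose $T_+<\infty$. Step 1, Duhamel's formula from $T_+$, and (2.2) give
$$\|u(t)\|_2\lesssim N^{2-s}(T_+-t)+N^{-s}\qquad\text{for all }N.$$
Hence $\|u(t)\|_2\to0$ as $t\to T_+$. Also $u\in C([0,T_+);L^2)$ by (2.7), and $f$ is bounded because $L^2\cap B_r\subset L^{p+1}$. By (3.1) with $h=0$, the mass is constant. So $u=0$, which is not bad.

**Step 3: some minimal solution has small low frequencies.** Let $\eta=\eta(E_c)$ be given by Proposition 5.1, and let $u$ be minimal. If $\sup_t\mu_N(u(t))\le\eta$ for all small $N$, there is nothing to prove.

Otherwise, let $K_n$ be the smallest $K$ such that $\mu_K(u(t))>\eta$ for some $t\in[0,n]$. It exists for large $n$. Indeed, $u\in Y_r([0,n])$ with $r<\infty$, so $\sup_{[0,n]}\mu_K(u(t))\to0$ as $K\to0$.

Choose $\sigma_n\in[0,n]$ and $y_n$ with $|u_{K_n}(\sigma_n,y_n)|>\eta K_n^{2/p}$. Then $K_n\to0$, and consequently $\sigma_n\to\infty$. The time-reversed solutions
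$$
v_n(t,x)=K_n^{-2/p}\,\overline{u(\sigma_n-K_n^{-2}t,\;y_n+K_n^{-1}x)},\qquad 0\le t\le K_n^2\sigma_n,
$$
have the following properties:

- they are bounded by $E_c$ in $B_r$, and $\|v_n\|_X\to\infty$;
- the trivial frame is an $\eta$-frame for them;
- $\mu_N(v_n(t))\le\eta$ for all $t$ and all $N<1$.

Proposition 6.4 gives a frame $\Gamma$ and a bad solution $U$, which is necessarily minimal. Along a subsequence, $\Gamma$ is either orthogonal or equivalent to the trivial frame.

Suppose it is orthogonal. Apply Lemma 6.3 to the trivial frame on $[0,\tau_n]$, and then apply Lemma 6.1 to $e^{-i\tau_n\Delta}v_n(\tau_n)$. This gives
$$\|U(t)\|_{B_r}^r+c(\eta)^r\le E_c^r\qquad\text{for every }t,$$
contradicting the definition of $E_c$.

So $\Gamma$ is equivalent to the trivial frame, and we may assume that its scale is a constant $N_*$. Passing to the weak limit gives $\mu_N(U(t))\le\eta$ for all $t$ and all $N<1/N_*$, as required.

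**Conclusion.** By Steps 1 and 2, the minimal solution found in Step 3 is a non-radiating solution on $[0,\infty)$. By Proposition 5.1 it is zero. This contradiction proves (7.1).

Now let $u$ be a strong solution as in Theorem 1. By (7.1), $\|u\|_{X(I)}\le C(E)$. Since $u$ lies locally in $Y_2$, (2.6) gives
$$\|u\|_{Y_2(I)}\le C(E)\|u(t_0)\|_{\dot H^s}.$$
This implies the stated bound, because $Y_2\subset L^m_{t,x}\cap L^\infty_t\dot H^s$.

Finally, the $X$ norm of $u$ on $[t,\sup I)$ tends to zero as $t\to\sup I$. By (2.4) and the Strichartz estimates, $e^{-it\Delta}u(t)$ converges in $\dot H^s$ as $t\to\sup I$. If $\sup I$ were finite, local existence would extend the solution. So a maximal solution is forward global and scatters. Time reversal gives the backward statement. ∎
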